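\documentclass[a4paper]{amsproc}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{cor}[lem]{Corollary}
\newtheorem{claim}[lem]{Claim}
\newtheorem{dfn}[lem]{Definition}
\numberwithin{equation}{section}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}

\title[Ergodicity of Generalized Interval Exchanges]{On Ergodicity of Lebesgue Measure and Conformal Measures of Generalized Interval Exchanges}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{37E05, 37A40, 37E20}
\keywords{generalized interval exchange, nonsingular ergodicity, conformal measure, Rauzy--Veech induction}

\begin{document}

\begin{abstract}
We extend the Herman--Katok ergodicity theorem to every genus. For almost every rotation number, every minimal generalized interval exchange whose log-derivative has bounded variation is ergodic for Lebesgue measure. The only condition on the rotation number is that one fixed finite path occurs in it infinitely often. As a consequence, the renormalizations of such a map approach the affine maps when it is smooth and has zero mean nonlinearity, which answers a question of Ghazouani. An example shows that minimality and unique ergodicity do not suffice for ergodicity.
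\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and Main Theorems}

A smooth circle diffeomorphism with irrational rotation number is conjugate to a rotation, but its invariant measure may be singular. Unique ergodicity therefore does not decide whether there are invariant sets of intermediate Lebesgue measure. That question is settled by the following classical result; see \cite{Herman}, \cite{KH} and \cite[Theorem~3.5.1]{Navas}.

\begin{theorem}[Herman, Katok]
A $C^1$ circle diffeomorphism with irrational rotation number, whose derivative has bounded variation, is ergodic for Lebesgue measure.
\end{theorem}

Circle diffeomorphisms are return maps of foliations of the torus. In higher genus their place is taken by generalized interval exchanges, and the Denjoy--Koksma inequality is lost. Even affine interval exchanges can have wandering intervals \cite{Levitt,CG,BHM}, and Marmi, Moussa and Yoccoz \cite{MMY} showed that this happens for almost every rotation number. For the minimal maps, one asks whether Theorem 1 survives. Ghazouani \cite[Question~1]{Gh} asked whether the renormalizations of a minimal map with zero mean nonlinearity and a reasonable rotation number approach the affine maps, and pointed out the link between this question and Lebesgue ergodicity.

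The closest earlier results are the following. Ghazouani and Ulcigrai \cite{GU} proved, for almost every rotation number, that the renormalizations of a smooth map either satisfy a priori bounds along a subsequence or diverge. In genus two they excluded divergence for minimal maps, and obtained a $C^1$ conjugacy when a boundary invariant vanishes. For affine maps, Trujillo \cite{Tr} proved that a typical rotation number and a log-slope vector in the central-stable space determine the map uniquely, which implies that these maps are ergodic. Conformal and invariant measures of affine maps of periodic type are studied in \cite{BFKT}. Here we treat nonlinear maps in every genus, with no assumption on their slopes or on their nonlinearity.

\medskip

To state the results, let $\cA$ be an alphabet of $d\geq2$ letters and let $\pi=(\pi_t,\pi_b)$ be an irreducible pair of bijections $\cA\to\{1,\dots,d\}$. A \emph{generalized interval exchange} (GIET) is a bijection $f$ of $[0,1)$ which maps $d$ half-open intervals, ordered by $\pi_t$, by increasing homeomorphisms onto $d$ half-open intervals, ordered by $\pi_b$. It is \emph{affine} if its branches are affine, and it is an \emph{interval exchange} (IET) if they are translations. We say that $f$ is of \emph{class P} if its branches are absolutely continuous and $\log Df$ agrees almost everywhere with a function of bounded variation. This class contains the affine and the $C^2$ GIETs. A \emph{wandering interval} is a nondegenerate interval whose iterates are pairwise disjoint, each lying in one of the $d$ exchanged intervals. A minimal map has none.

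The \emph{rotation number} of $f$ is the path in the Rauzy diagram traced by its Rauzy--Veech induction. Following \cite{MMY}, we call $f$ \emph{irrational} if this path is the rotation number of an IET without connections.

\begin{theorem}\label{thm:erg}
Every Rauzy diagram contains a finite path $\Gamma$ with the following property. Let $f$ be an irrational GIET of class P such that
\begin{equation}\label{rec}\tag{$\boldsymbol R$}
\Gamma\text{ occurs infinitely often in the rotation number.}
\end{equation}
Then one of the following holds.
\begin{enumerate}
\item $f$ has no wandering interval and is ergodic for Lebesgue measure.
\item $f$ has a wandering interval whose orbit has full Lebesgue measure.
\end{enumerate}
In particular, if $f$ is minimal then it is ergodic for Lebesgue measure.
\end{theorem}

For every $\pi$, Condition \eqref{rec} holds for a set of IETs which has full measure and is residual. It also holds for every periodic path that contains $\Gamma$. It places no restriction on the growth of the induction matrices.

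Theorem \ref{thm:erg} follows from a statement about IETs. Let $T$ be an IET without connections, viewed as a homeomorphism of its ordered Cantor model $X$ (Section \ref{sec:pre}). Given $\varphi:X\to\R$, a Borel measure $\nu$ is \emph{$\varphi$-conformal} if $\nu(TE)=\int_Ee^{\varphi}\,d\nu$ for all Borel sets $E$.

\begin{theorem}\label{thm:conf}
If $T$ satisfies \eqref{rec}, then every function $\varphi$ of bounded variation admits at most one $\varphi$-conformal probability measure.
\end{theorem}

For rotations, uniqueness results of this kind are in \cite{DY,CGu}. For $\varphi=0$ the statement is unique ergodicity \cite{Masur,Veech82}. For $\varphi$ constant on each exchanged interval, the question goes back to \cite{MMY} and is the subject of \cite{Tr}. Nonlinear maps require general $\varphi$.

The next theorem answers Ghazouani's question for all rotation numbers satisfying \eqref{rec}. Let $f_n$ be the $n$th Rauzy--Veech induced map of $f$, and let $\mathcal V(f_n)$ be the sum, over its $d$ branches, of the total variation of $\log Df_n$.

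\begin{theorem}\label{thm:ren}
Let $f$ be a minimal irrational GIET of class P satisfying \eqref{rec}. Suppose that $\log Df$ is absolutely continuous on each exchanged interval, with derivative $\eta\in L^1$. Then
$$\lim_{n\to\infty}\mathcal V(f_n)=\Big|\int_0^1\eta(x)\,dx\Big|.$$
In particular, if $\int\eta=0$, the branches of $f_n$, affinely rescaled to maps of $[0,1]$ onto itself, converge to the identity in $C^1$.
\end{theorem}

Finally, the unconditional form of Theorem 1 is false in higher genus, even if unique ergodicity is assumed.

\begin{theorem}\label{thm:ex}
There is a minimal and uniquely ergodic affine interval exchange which is not ergodic for Lebesgue measure.
\end{theorem}

\subsection{About the Proof}

By bounded distortion, any two conformal measures are proportional on each Rauzy--Veech tower, up to a bounded factor. So it suffices to find, at infinitely many scales, one tower on which every conformal measure has definite mass. When the Birkhoff sums along the towers stay bounded, this is essentially the classical argument. When they diverge, the mass concentrates near the maxima of the Birkhoff sums, as in \cite{CG,BHM,MMY}. The danger is then that different measures use different maxima.

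We exclude this by designing $\Gamma$. It describes a sequence of long twists in cylinders, each much shorter than the preceding one. The first twists ensure that no letter has a much higher peak than the cylinder passages next to it. The later twists come in triples $\beta,\gamma,\beta$. For a suitable triple, the Birkhoff sums form a rising sawtooth whose highest points all lie in one fixed word. The design fails only when the sums are nearly equal on all letters other than the core of the cylinder. A summation by parts shows that in this case they are bounded. No Lyapunov exponents are used.

\section{Preliminaries}\label{sec:pre}

The facts in this section are standard; see \cite{Keane,Rauzy,Veech82,Yoccoz} and \cite[Section~1]{MMY}. We allow IETs on intervals of any length, and write $(\pi,\lambda)$ for the IET with length vector $\lambda\in\R_+^{\cA}$.

\subsection*{The Cantor Model and the Towers}

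Let $T=(\pi,\lambda)$ have no connection. In its closed domain, double every interior point that lies in the orbit of a singularity. This gives a linearly ordered Cantor set $X$, on which $T$ acts as a minimal homeomorphism and whose points are separated by their two-sided itineraries. Intervals and variation in $X$ refer to this order.

After $n$ steps of Rauzy--Veech induction we get the first return map $(\pi^{(n)},\lambda^{(n)})$ to a clopen interval $X_n$, with exchanged intervals $X_{n,\alpha}$ and return times $q_{n,\alpha}$. The intervals $T^jX_{n,\alpha}$, $0\leq j<q_{n,\alpha}$, are the \emph{floors of level $n$}. They partition $X$.

The sets $X_n$ decrease to the single point $\min X$. Hence, for fixed $m$ and large $n$, the itinerary over the times $[-2m,2m]$ is constant on $X_n$, and the itinerary over $[-m,m]$ is constant on every floor. It follows that every clopen set is a union of floors of level $n$ for all large $n$.

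The order of the floors, their stacking into towers and the inclusions between floors of different levels depend only on the path. They are the same for every GIET with that path.

\subsection*{Paths and Cones}

A finite path $\gamma$ has a nonnegative unimodular integer matrix $B_\gamma$. The IETs whose induction begins with $\gamma$ are those with $\lambda\in B_\gamma^{\mathsf T}\R_+^{\cA}$. For almost every $\lambda$ there is no connection, the closures of these cones along the rotation number decrease to the ray through $\lambda$, and the rotation number contains every finite path of the diagram infinitely often \cite{Masur,Veech82}.

Every Rauzy diagram is strongly connected and has a path with a strictly positive matrix. It also has a vertex with $\pi_t(a)=d$ and $\pi_b(a)=1$ for some letter $a$ \cite{Rauzy}.

\subsection*{Suspension Data}

The translation vector of $(\pi,\lambda)$ is $\Omega_\pi\lambda$, where
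$$(\Omega_\pi\lambda)_\alpha=\sum_{\pi_b(\beta)<\pi_b(\alpha)}\lambda_\beta-\sum_{\pi_t(\beta)<\pi_t(\alpha)}\lambda_\beta .$$
Fix $\tau\in\R^{\cA}$ with
\begin{equation}\label{eq:susp}
\sum_{\pi_t(\alpha)\leq k}\tau_\alpha>0>\sum_{\pi_b(\alpha)\leq k}\tau_\alpha,\qquad1\leq k<d,
\end{equation}
for instance $\tau=\pi_b-\pi_t$. Let $B_n$ be the matrix of the first $n$ steps, so that $\lambda=B_n^{\mathsf T}\lambda^{(n)}$, and define $\tau^{(n)}$ by $\tau=B_n^{\mathsf T}\tau^{(n)}$. Then $\tau^{(n)}$ satisfies \eqref{eq:susp} for $\pi^{(n)}$. The vectors $h^{(n)}=-\Omega_{\pi^{(n)}}\tau^{(n)}$ are positive and satisfy $h^{(n)}=B_nh^{(0)}$. We put $H_n=\max_\alpha h^{(n)}_\alpha$.

\section{Notations and Asymptotic Symbols}\label{sec:not}

Until the end of Section \ref{sec:bdd} we fix $T$ and a function $\varphi:X\to\R$ of total variation $V<\infty$ that admits a conformal probability measure. We write $S_j\varphi=\sum_{i=0}^{j-1}\varphi\circ T^i$ and $x^+=\max(x,0)$.

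A \emph{section} is a clopen interval $Y\subset X$ with a partition into clopen intervals $Y_\alpha$, $\alpha\in\cA$, such that the first return time to $Y$ is a constant $q_\alpha$ on $Y_\alpha$ and the \emph{floors} $T^jY_\alpha$, $0\leq j<q_\alpha$, are intervals. The return map is denoted by $T_Y$. Pick $y_\alpha\in Y_\alpha$ and set
$$\omega_\alpha=S_{q_\alpha}\varphi(y_\alpha),\qquad P_\alpha=\log\sum_{0\leq j<q_\alpha}e^{S_j\varphi(y_\alpha)}.$$
Since the floors are disjoint intervals,
\begin{equation}\label{eq:dist}
|S_j\varphi(y)-S_j\varphi(y_\alpha)|\leq V,\qquad y\in Y_\alpha,\quad0\leq j\leq q_\alpha .
\end{equation}
A conformal probability measure satisfies $\nu(T_YY)=\nu(Y)>0$. Together with \eqref{eq:dist} this gives
\begin{equation}\label{eq:sign}
\min_\alpha\omega_\alpha\leq V\quad\text{and}\quad\max_\alpha\omega_\alpha\geq-V.
\end{equation}

Let $(\alpha_i:i\in\Z)$ be the $T_Y$-itinerary of $y\in Y$. The \emph{weight} of position $i$ is
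$$W_i(y)=P_{\alpha_i}+\sum_{0\leq s<i}\omega_{\alpha_s}\quad(i\geq0),\qquad W_i(y)=P_{\alpha_i}-\sum_{i\leq s<0}\omega_{\alpha_s}\quad(i<0).$$
The weights of the positions in a finite word are given by the first formula.

The path $\Gamma$ will depend on a large integer $N$. We use two kinds of constants, whose values may change from line to line. A constant $C$ depends only on $d$. A constant $C'$ may also depend on $\Gamma$, $N$, $\varphi$ and $\tau$, but not on the level $n$. For $v\geq0$ we write
$$u=O(v)\iff|u|\leq Cv+C'.$$

\section{Domination and Uniqueness}

The following property forces all conformal measures to overlap.

\begin{dfn}
A section $Y$ is \emph{$(L,K)$-dominated} if there is a word $w$ of length at most $3$ with the following property. For every $y\in Y$ there is a position $j$, $|j|\leq L$, which lies in an occurrence of $w$ in the $T_Y$-itinerary of $y$ and satisfies $W_0(y)\leq W_j(y)+K$.
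\end{dfn}

\begin{lem}\label{lem:dom}
There is $c=c(L,K,V)>0$ such that, if $Y$ is $(L,K)$-dominated and $E$ is a union of floors of $Y$, then any two conformal probability measures satisfy
$$\nu(E)+\nu'(X\setminus E)\geq c.$$
\end{lem}

\begin{proof}
Write $w=w_0\cdots w_{m-1}$. Let $Z\subset Y$ be the set of points whose itinerary begins with $w$, and let $U=\bigcup_{0\leq i<m}T_Y^iZ$ and $Q=\sum_iq_{w_i}$. By \eqref{eq:dist}, the logarithm of the Radon--Nikodym derivative of $T_Y^j$ at $y$ differs from $W_j(y)-W_0(T_Y^jy)$ by at most $|j|V$. Therefore
\begin{align*}
1=\nu(X)\leq e^V\int_Ye^{W_0}\,d\nu&\leq e^{V+K}\sum_{|j|\leq L}\int_{T_Y^{-j}U}e^{W_j}\,d\nu\\
&\leq(2L+1)e^{(L+1)V+K}\int_Ue^{W_0}\,d\nu\\
&\leq(2L+1)e^{(L+2)V+K}\sum_{0\leq s<Q}\nu(T^sZ).
\end{align*}
Fix $z\in Z$, and let $(p_s:0\leq s<Q)$ be the probability vector proportional to $e^{S_s\varphi(z)}$. By \eqref{eq:dist}, $\nu(T^sZ)$ equals $e^{S_s\varphi(z)}\nu(Z)$ up to a factor $e^{\pm3V}$. Hence $\nu(T^sZ)\geq c_1p_s$ for all $s$, where $c_1=c_1(L,K,V)>0$. The same holds for $\nu'$, with the same vector $p$.

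Each $T^sZ$ lies in a floor, and so either in $E$ or in its complement. No point belongs to more than three of these sets. Summing over $s$ proves the lemma with $c=c_1/3$.
\end{proof}

\begin{cor}\label{cor:dom}
Suppose that for some $L$ and $K$, and for infinitely many $n$, there is an $(L,K)$-dominated section whose floors refine the floors of level $n$. Then the conformal probability measure is unique.
\end{cor}

\begin{proof}
Suppose that $\nu_1\neq\nu_2$ are conformal probability measures. The density $g=d\nu_1/d(\nu_1+\nu_2)$ is $T$-invariant. Hence the normalized restrictions of $\nu_1+\nu_2$ to $\{g>1/2\}$ and to $\{g<1/2\}$ are mutually singular conformal probability measures $\nu$ and $\nu'$. Choose a clopen set $E$ with $\nu(E)+\nu'(X\setminus E)<c$. It is a union of floors of level $n$ for all large $n$, contradicting Lemma \ref{lem:dom}.
\end{proof}

\section{Cylindrical Exchanges}\label{sec:cyl}

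Fix a letter $a$ and let $\cB=\cA\setminus\{a\}$. We call $\pi$ \emph{cylindrical} if $\pi_t(a)=d$ and $\pi_b(a)=1$. We choose $a$ so that our Rauzy diagram has a cylindrical vertex $\pi_*$. The next proposition is proved in Appendix \ref{app:move}.

\begin{prop}\label{prop:move}
Let $\pi$ be cylindrical, $c\in\cB$ and $m\geq1$. There are a cylindrical $\pi'$ and an invertible linear map $\Phi$, with $\Phi\R_+^{\cA}\subset\R_+^{\cA}$, such that for every $\lambda'\in\R_+^{\cA}$ the IET $(\pi,\Phi\lambda')$ induces $(\pi',\lambda')$ on a subinterval. The itineraries up to the first return are
$$a^i\beta a^j\ \text{ for the new letter }\beta\in\cB,\qquad a^ic\,a^j\ \text{ for the new letter }a,$$
where $i\in\{0,1\}$ and $j\in\{m,m+1\}$ depend on the letter.
\end{prop}

We call this induction a \emph{$c$-move of size $m$}.

\subsection{The Path $\Gamma$}

Let $\Gamma_1$ be a path ending at $\pi_*$ with a strictly positive matrix, and let $M$ be the largest entry of this matrix. Let $c_0,\dots,c_{r-1}$ be the sequence in $\cB$ consisting of, in this order,
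\begin{itemize}
\item every letter of $\cB$, once;
\item the triple $\beta,\gamma,\beta$, for every ordered pair of distinct letters $\beta,\gamma\in\cB$;
\item one more arbitrary letter.
\end{itemize}
Thus $r\geq d$, and $r$ depends only on $d$. Let $N$ be a large integer, depending only on $d$ and $M$, which will be fixed in Section \ref{sec:div}. Put $N_k=N^{r-k}$.

By Proposition \ref{prop:move}, there is a nonempty open cone of length vectors over $\pi_*$ for which one can perform successively the $c_k$-moves of sizes $N_k$, $0\leq k<r$. Take a typical vector in this cone. A long enough initial segment $\Gamma_2$ of its rotation number has its whole cone $B_{\Gamma_2}^{\mathsf T}\R_+^{\cA}$ inside this open cone. We define
$$\Gamma=\Gamma_1\Gamma_2 .$$

Fix an occurrence of $\Gamma$ in the rotation number of $T$, and let $n$ be the time at which $\Gamma_1$ ends. From $h^{(n)}=B_{\Gamma_1}h^{(n-|\Gamma_1|)}$ we get
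\begin{equation}\label{eq:bal}
h^{(n)}_a\geq H_n/M .
\end{equation}
The moves give sections $X_n=Y^0\supset Y^1\supset\dots\supset Y^r$, whose floors refine the floors of level $n$. Denote their data by $\omega^k_\alpha$ and $P^k_\alpha$, and write
$$\delta_k=\omega^k_a,\qquad J^k_\beta=\omega^k_\beta\ \ (\beta\in\cB),\qquad A=\max_{\beta\in\cB}|J^0_\beta|,\qquad\varepsilon_k=A/N_k .$$
Note that $\varepsilon_{k+1}=N\varepsilon_k$ and $\varepsilon_{r-1}=A/N$.

\subsection{Estimates Along the Moves}

\begin{lem}\label{lem:sums}
For $0\leq k<r$ and $\beta\in\cB$ we have $\delta_k=O(\varepsilon_k)$ and
\begin{equation}\label{eq:rec}
\delta_{k+1}=J^k_{c_k}+N_k\delta_k+O(\varepsilon_k),\qquad J^{k+1}_\beta=J^k_\beta+N_k\delta_k+O(\varepsilon_k).
\end{equation}
For $1\leq k\leq r-2$ we have
\begin{equation}\label{eq:drift}
N_k\delta_k=J^0_{c_{k-1}}-J^0_{c_k}+O(A/N).
\end{equation}
\end{lem}

\begin{proof}
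By Proposition \ref{prop:move} and \eqref{eq:dist}, each $\omega^{k+1}_\alpha$ is within $C'$ of $J^k_\beta+m\delta_k$. Here $N_k\leq m\leq N_k+2$, and $\beta$ is the one letter of $\cB$ in the return word. Applying \eqref{eq:sign} to $Y^{k+1}$ gives
$$N_k|\delta_k|\leq\max_\beta|J^k_\beta|+C'.$$
It follows that $\max_\beta|J^{k+1}_\beta|\leq4\max_\beta|J^k_\beta|+C'$. By induction $J^k_\beta=O(A)$. This gives $\delta_k=O(\varepsilon_k)$, and then \eqref{eq:rec}.

By \eqref{eq:rec}, the $k$th move changes a difference $J_\beta-J_\gamma$ by $O(\varepsilon_k)$. For $1\leq k<r$ it also gives $J^k_{c_{k-1}}=\delta_k+O(\varepsilon_{k-1})=O(\varepsilon_k)$. Hence
$$J^k_{c_k}=J^0_{c_k}-J^0_{c_{k-1}}+O(\varepsilon_k).$$
Insert this in the first relation of \eqref{eq:rec}. For $k\leq r-2$ we have $\delta_{k+1}=O(A/N)$, and \eqref{eq:drift} follows.
\end{proof}

The next lemma says that once a letter has been used for a move, its weight cannot exceed by much the weights of both adjacent letters $a$. It needs no information about the numbers $P^0_\alpha$.

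\begin{lem}\label{lem:peaks}
If $1\leq k<r$ and $\beta\in\{c_0,\dots,c_{k-1}\}$, then
$$P^k_\beta\leq P^k_a+(J^k_\beta)^++O(\varepsilon_k).$$
\end{lem}

\begin{proof}
We pass from $k$ to $k+1$, for $0\leq k\leq r-2$. The statement for $k=0$ is empty. Write $c=c_k$. All relations in this proof hold up to $O(\varepsilon_{k+1})$.

Lemma \ref{lem:sums} gives $J^k_c+N_k\delta_k=0$ and $J^k_\beta=J^k_c+J^{k+1}_\beta$. By \eqref{eq:dist}, $P^{k+1}_\alpha$ is within $C'$ of the largest weight in the return word of $\alpha$. Along a run of letters $a$ the weight is an affine function of the position, so it is largest at an end of the run. Reading the words $a^ica^j$ and $a^i\beta a^j$, we obtain
\begin{align*}
P^{k+1}_a&\geq\max\big(P^k_c,\ P^k_a+(J^k_c)^+\big),\\
P^{k+1}_\beta&\leq\max\big(P^k_\beta,\ P^k_a+\max(0,J^k_\beta,J^{k+1}_\beta)\big).
\end{align*}
Since $\max(0,J^k_\beta,J^{k+1}_\beta)\leq(J^k_c)^++(J^{k+1}_\beta)^+$, the second entry in the bound for $P^{k+1}_\beta$ is at most $P^{k+1}_a+(J^{k+1}_\beta)^+$.

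It remains to bound the first entry, $P^k_\beta$. If $\beta=c$, it is at most $P^{k+1}_a$. If $\beta\in\{c_0,\dots,c_{k-1}\}$, it is at most the second entry, by the induction hypothesis.
\end{proof}

\section{Proof of the Divergent Scenario}\label{sec:div}

Here we treat the occurrences of $\Gamma$ for which $A$ is large. We need the following bound, which is proved in Appendix \ref{app:susp}.

\begin{prop}\label{prop:susp}
For every $n$, the vector $\omega$ of the section $X_n$ satisfies
$$\Big|\sum_{\alpha\in\cA}\tau^{(n)}_\alpha\omega_\alpha\Big|\leq C'H_n.$$
\end{prop}

\begin{prop}\label{prop:div}
Let $N$ be large enough in terms of $d$ and $M$. There are $A_0$, $L$ and $K$, independent of $n$, such that if $A>A_0$ then one of the sections $Y^k$ is $(L,K)$-dominated.
\end{prop}

\begin{proof}
Put $\kappa=1/(4dM)$.

\begin{claim}\label{cl:spread}
If $N$ and $A_0$ are large enough, there are $\beta,\gamma\in\cB$ with $J^0_\gamma-J^0_\beta\geq\kappa A$.
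\end{claim}

\begin{proof}
By \eqref{eq:susp}, $h^{(n)}_\alpha$ is the sum of two nonnegative numbers: the sum of $\tau^{(n)}$ over the letters before $\alpha$ in the top order, and minus the corresponding sum in the bottom order. Both therefore lie in $[0,H_n]$. Since $a$ is last on top and first on the bottom, it follows that
$$|\tau^{(n)}_\alpha|\leq H_n\ \text{ for all }\alpha\in\cA,\qquad\sum_{\beta\in\cB}\tau^{(n)}_\beta=h^{(n)}_a.$$
Suppose that all differences $J^0_\gamma-J^0_\beta$ are smaller than $\kappa A$. Compare each $J^0_\beta$ with one of absolute value $A$. Proposition \ref{prop:susp} and \eqref{eq:bal} give
$$C'H_n\geq h^{(n)}_aA-d\kappa AH_n-|\delta_0|H_n\geq H_n\Big(\frac{3A}{4M}-|\delta_0|\Big).$$
By Lemma \ref{lem:sums}, $|\delta_0|\leq CA/N+C'$. For $N\geq4CM$ we get $A\leq C'$, which is excluded if $A_0$ is large.
\end{proof}

Fix such $\beta$ and $\gamma$. Choose $k$ so that $(c_{k-1},c_k,c_{k+1})$ is the listed triple $(\beta,\gamma,\beta)$. Then $d\leq k\leq r-3$. By \eqref{eq:drift},
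$$N_k\delta_k\leq-\kappa A+O(A/N),\qquad N_{k+1}\delta_{k+1}\geq\kappa A+O(A/N).$$
For $N\geq4C/\kappa$ and $A_0$ large, both errors are at most $\kappa A/2$. Setting $G=\kappa N\varepsilon_k/2$, we obtain
\begin{equation}\label{eq:saw}
N_k\delta_k\leq-G<0,\qquad\delta_{k+1}\geq G .
\end{equation}
We show that $Y^k$ is dominated, with the word $w=a\gamma a$.

Consider a $T_{Y^k}$-itinerary, and call the occurrences of letters of \(\cB\) \emph{jumps}. The itinerary is a concatenation of return words of $Y^{k+1}$, each containing one jump. So consecutive jumps are separated by a run of $a$'s of length between $N_k$ and $N_k+2$. For the same reason, a $T_{Y^{k+1}}$-itinerary has no two adjacent letters of $\cB$. The return word of the letter $a$ of $Y^{k+1}$ contains the jump $\gamma$. Hence
\begin{equation}\label{eq:iso}
\text{of any two consecutive jumps, at least one is }\gamma .
\end{equation}

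Call the first position of a run its \emph{head}. A head is \emph{good} if the preceding jump is $\gamma$. Good heads and jumps $\gamma$ lie in occurrences of $w$. We record three comparisons of weights.

\begin{enumerate}
\item Since $\delta_k<0$, no position of a run is heavier than its head. By \eqref{eq:saw}, the last position of the run is lighter than the head by at least $G+O(\varepsilon_k)$.
\item If a head is not good, the next jump is $\gamma$ by \eqref{eq:iso}, so the next head is good. By \eqref{eq:rec} and \eqref{eq:saw}, the next head is heavier by
$$J^k_\gamma+N_k\delta_k+O(\varepsilon_k)=\delta_{k+1}+O(\varepsilon_k)\geq G+O(\varepsilon_k).$$
\item The weight of a jump exceeds the larger weight of its two adjacent positions by at most $O(\varepsilon_k)$. This is Lemma \ref{lem:peaks}, which applies to every letter of $\cB$ because $k\geq d$.
\end{enumerate}

We now fix $N$ so large that $\kappa N/2$ also exceeds the sum of the constants $C$ in these three error terms. The gain $G$ then absorbs the errors, up to a constant $C'$.

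By (1) and (2), every position in a run is at most $C'$ heavier than some good head, namely its own head or the next one. Consider finally a jump other than $\gamma$. By \eqref{eq:iso}, the position on its left ends a run with a good head, so (1) applies to it. The position on its right is a head which is not good, so (2) applies to it. Each of the two is thus lighter than a good head by at least $G+O(\varepsilon_k)$. By (3), the jump is at most $C'$ heavier than one of these two good heads.

All positions compared are within distance $2N_0+6$. So $Y^k$ is $(2N_0+6,C')$-dominated.
\end{proof}

\section{Proof of the Bounded Scenario}\label{sec:bdd}

\begin{prop}\label{prop:bdd}
There are $L$ and $K$, independent of $n$, such that if $A\leq A_0$ then $Y^0$ is $(L,K)$-dominated.
\end{prop}

\begin{proof}
By Lemma \ref{lem:sums}, $|\omega^0_\alpha|\leq C'$ for all $\alpha\in\cA$. Write all return words in the letters of $Y^0$. By induction, the word of a letter $\beta\in\cB$ of $Y^k$ contains $\beta$, and the word of the letter $a$ of $Y^k$ contains $a,c_0,\dots,c_{k-1}$. So the word of the letter $a$ of $Y^{d-1}$ contains all of $\cA$, and hence so does every word of $Y^d$. These words have length at most $\prod_{k<d}(N_k+3)$. Thus every letter occurs with gaps at most $L=2\prod_{k<d}(N_k+3)$ in every $T_{Y^0}$-itinerary.

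Let $w$ be a letter maximizing $P^0_\alpha$. If $w$ occurs at position $j$, where $|j|\leq L$, then $W_0\leq W_j+L\max_\alpha|\omega^0_\alpha|$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:conf}]
The integer $N$, and hence $\Gamma$, depends only on the Rauzy diagram. We may assume that $\varphi$ admits a conformal probability measure. By Propositions \ref{prop:div} and \ref{prop:bdd}, each occurrence of $\Gamma$ gives a dominated section, with constants independent of the occurrence. Under \eqref{rec} there are infinitely many occurrences, and Corollary \ref{cor:dom} applies.
\end{proof}

\section{Proofs for Generalized Interval Exchanges}

\begin{proof}[Proof of Theorem \ref{thm:erg}]
Let $T$ be an IET without connections that has the rotation number of $f$. For $x\in[0,1)$, the floors of $f$ containing $x$ correspond to a decreasing sequence of floors in $X$. Their intersection is one point, which we call $\iota(x)$. The map $\iota$ is nondecreasing.

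We have $\iota\circ f=T\circ\iota$. This is immediate unless $x$ lies in a top floor at every level, and in that case both sides equal $\min X$. The fibers of $\iota$ are intervals. Since $T$ is aperiodic, a nondegenerate fiber is a wandering interval. Conversely, the points of a wandering interval share their itinerary, so it lies in a fiber.

Let $\psi$ be a version of $\log Df$ of bounded variation. If $\iota^{-1}(\xi)=\{x\}$, put $\varphi(\xi)=\psi(x)$. If $\iota^{-1}(\xi)$ is a nondegenerate interval $I$, put
$$\varphi(\xi)=\log\frac{|f(I)|}{|I|}\in\big[\inf_I\psi,\ \sup_I\psi\big].$$
The variation of $\varphi$ on the image of $\iota$ is at most that of $\psi$. Write $\varphi$ there as a difference of two bounded monotone functions, and extend both monotonically to $X$. The measure $\nu=\iota_*\mathrm{Leb}$ is $\varphi$-conformal, because
$$\nu(TE)=\mathrm{Leb}\big(f(\iota^{-1}E)\big)=\int_{\iota^{-1}E}e^{\psi}\,dx=\int_Ee^{\varphi}\,d\nu .$$
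Its normalized restriction to an invariant set of positive measure is conformal as well. By Theorem \ref{thm:conf}, $\nu$ is therefore ergodic.

If $f$ has no wandering interval, then $\iota$ is a Borel injection, and so Lebesgue measure is ergodic. Otherwise $\nu$ has an atom, and by ergodicity it is carried by the orbit of that atom. The fiber over the atom is a wandering interval whose orbit has full measure.
\end{proof}

The next argument makes precise the link with ergodicity indicated in \cite{Gh}. The use of martingales to control nonlinearity goes back to Katznelson and Ornstein \cite{KO}.

\begin{proof}[Proof of Theorem \ref{thm:ren}]
Let $I_n$ be the domain of $f_n$ and $q_n(x)$ the return time. Call $\{f^j(x):0\leq j<q_n(x)\}$ the \emph{column} over $x\in I_n$. Let $\mathcal F_n$ be the sigma-algebra of Borel unions of columns. These sigma-algebras decrease with $n$. On the column over $x$, the conditional expectation for Lebesgue measure is
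$$\mathbf E(\eta\mid\mathcal F_n)=\frac{\sum_{j<q_n(x)}\eta(f^jx)\,Df^j(x)}{\sum_{j<q_n(x)}Df^j(x)} .$$
By the chain rule, the numerator equals $D\log Df_n(x)$. Changing variables on each floor gives
$$\big\|\mathbf E(\eta\mid\mathcal F_n)\big\|_{L^1}=\int_{I_n}|D\log Df_n|\,dx=\mathcal V(f_n).$$
Since $f$ has no wandering interval, $\bigcap_nI_n=\{0\}$. So whenever $f(x)\neq0$, the points $x$ and $f(x)$ lie in one column for large $n$. Every set in $\bigcap_n\mathcal F_n$ is thus invariant up to a null set, and is trivial by Theorem \ref{thm:erg}. By the reverse martingale theorem, $\mathbf E(\eta\mid\mathcal F_n)\to\int\eta$ in $L^1$. This proves the first assertion.

The log-derivative of a rescaled branch vanishes somewhere and has variation at most $\mathcal V(f_n)$. This proves the second.
\end{proof}

\section{An Example}

Here we prove Theorem \ref{thm:ex}. We combine Herman's piecewise affine circle maps \cite{Herman} with Veech's two-point extensions of rotations \cite{Veech69}. The cocycle will be a coboundary for the conformal measure, but not for the invariant one.

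Choose an irrational $\rho$ with infinitely many convergents $p/q$ such that $q$ is odd and $0<q\rho-p<q^{-3}$. For instance, take the first partial quotient odd, and the others even and rapidly increasing. Let $R$ be the rotation of $\R/\Z$ by $\rho$. Let $\varphi=1$ on $[0,1/2)$ and $\varphi=-1$ on $[1/2,1)$.

Take a circle homeomorphism with slopes $e$ and $1/e$ on two complementary arcs, and compose it with a rotation to get a map $g$ of rotation number $\rho$. By Denjoy's theorem for piecewise affine maps \cite{Herman}, $g$ is conjugate to $R$. The integral of $\log Dg$ against the invariant measure vanishes, since otherwise an iterate of $g$ would expand everywhere or contract everywhere. So both arcs have invariant measure $1/2$. We can therefore choose the conjugacy so that it takes Lebesgue measure to a $\varphi$-conformal measure $\nu$ for $R$.

We select inductively convergents $p_k/q_k$ as above. Put
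$$\eta_k=q_k\rho-p_k,\qquad\theta_k=q_k\eta_k<q_k^{-2},\qquad m_k=\lfloor1/(16\theta_k)\rfloor,$$
and let $b_0=1/4$ and $b_k=b_{k-1}+2m_k\eta_k$. Then $b_k-b_{k-1}\leq1/(8q_k)$, and $b_k\equiv1/4+n_k\rho\pmod1$ with $n_k=\sum_{i\leq k}2m_iq_i$. Define
$$E_k=\bigcup_{0\leq j<m_k}\big[b_{k-1}+2j\eta_k,\ b_{k-1}+(2j+1)\eta_k\big),\qquad G_k=\bigcup_{0\leq i<q_k}R^iE_k .$$
The intervals $R^i[b_{k-1},b_k)$, $0\leq i<q_k$, are pairwise disjoint, and $[b_{k-1},b_k)$ is the disjoint union of $E_k$ and $R^{q_k}E_k$. Hence
\begin{equation}\label{eq:cob}
\mathbf 1_{[b_{k-1},b_k)}\equiv\mathbf 1_{G_k}+\mathbf 1_{G_k}\circ R^{-1}\pmod2 .
\end{equation}
We take the sequence so sparse that
\begin{itemize}
\item $q_1\geq10$ and $q_k\geq2^kq_{k-1}$;
\item $n_{k-1}\eta_k\leq1/100$;
\item $\sum_{i<k}\mathbf 1_{G_i}$ agrees with its translate by $\eta_k$ outside a set of Lebesgue measure at most $1/k$.
\end{itemize}
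Let $b=\lim b_k<1$ and $\chi=\mathbf 1_{[1/4,b)}$. Define an IET on $\R/\Z\times\Z/2\Z$ by
$$F(x,s)=\big(Rx,\ s+\chi(Rx)\big).$$

\begin{claim}\label{cl:nonerg}
$F$ is not ergodic for the product of $\nu$ and the counting measure.
\end{claim}

\begin{proof}
Write $q=q_k$ and $\theta=\theta_k\leq1/100$. Suppose that $qx$ is at distance more than $\theta$ from $\frac12\Z$. Then $x+i\rho$ and $x+ip_k/q$ lie in the same half of the circle for $0\leq i<q$. As $q$ is odd, this gives $\sum_{0\leq i<q}\varphi(R^ix)=\varphi(qx)$.

For $x\in G_k$ we have
$$qx\in q/4+[0,\,1/8+1/50]\pmod1 .$$
This arc is at distance more than $1/10$ from $\frac12\Z$. The map $R^q$ moves $qx$ by $\theta$. Put $\ell_k=\lfloor1/(20\theta)\rfloor$. During $\ell_k$ steps of $R^q$ in either direction, the sum above therefore keeps the same value $\pm1$, and this value does not depend on $x\in G_k$. So one of the two maps $R^{\pm\ell_kq}$ multiplies the measure of $G_k$ by $e^{\ell_k}$. Hence $\nu(G_k)\leq e^{-\ell_k}$, which is summable.

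By the Borel--Cantelli lemma, $u=\sum_k\mathbf 1_{G_k}$ is finite $\nu$-almost everywhere. By \eqref{eq:cob}, $s+u(x)\bmod2$ is a nonconstant invariant function.
\end{proof}

\begin{claim}\label{cl:ue}
$F$ is uniquely ergodic and minimal.
\end{claim}

\begin{proof}
Suppose that $F$ is not ergodic for Lebesgue measure. Then $\chi\equiv v+v\circ R^{-1}$ almost everywhere, for some Lebesgue measurable $v$ with values in $\Z/2\Z$. Consequently
$$\sum_{0\leq i<q_k}\chi\circ R^{-i}\equiv v+v\circ R^{-q_k}\pmod 2$$
tends to zero in Lebesgue measure.

Split $[1/4,b)$ at $b_{k-1}$ and $b_k$, and consider the three contributions to this sum modulo $2$. By \eqref{eq:cob} and the third sparseness condition, the first vanishes outside a set of measure at most $1/k$. The third vanishes outside a set of measure at most $q_k(b-b_k)$, which tends to $0$. The second is the indicator of a set of measure $2m_k\theta_k$, which tends to $1/8$. This contradiction shows that Lebesgue measure is ergodic.

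We now use Furstenberg's argument \cite{Fu}. The average of an invariant probability measure and its image under $s\mapsto s+1$ is normalized Lebesgue measure, because $R$ is uniquely ergodic. So the invariant measure is absolutely continuous, and by ergodicity it equals normalized Lebesgue measure.

Finally, the domain of an IET splits into finitely many invariant finite unions of intervals, each periodic or minimal \cite[Section~14.5]{KH}. Ergodicity of Lebesgue measure leaves a single, minimal, component.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ex}]
On each of the two circles, change coordinates by the conjugacy between $R$ and $g$. Cut the circles open and place them side by side. Then $F$ becomes an affine interval exchange, which is minimal and uniquely ergodic by Claim \ref{cl:ue}. The measure of Claim \ref{cl:nonerg} becomes Lebesgue measure.
\end{proof}

\appendix

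\section{Construction of the Moves}\label{app:move}

\begin{proof}[Proof of Proposition \ref{prop:move}]
Let $(\pi,\lambda)$ be cylindrical and put $\Lambda=\sum_{\beta\in\cB}\lambda_\beta$. The map acts on the interval $[\Lambda,\Lambda+\lambda_a)$ of the letter $a$ by $x\mapsto x-\Lambda$. It sends $[0,\Lambda)$ onto $[\lambda_a,\lambda_a+\Lambda)$.

\subsubsection*{Case 1}
Suppose that $\pi_t(c)=d-1$. Given $\lambda'$, set $\lambda_\beta=\lambda'_\beta$ for $\beta\in\cB\setminus\{c\}$, and $\lambda_c=\lambda'_c+\lambda'_a$. Let $\sigma$ be the sum of $\lambda_\beta$ over the letters of $\cB$ that precede $c$ in the bottom order, and set
$$\lambda_a=(m+1)\Lambda-\sigma-\lambda'_c .$$
The map $\Phi:\lambda'\mapsto\lambda$ is linear and invertible, and $m\Lambda<\lambda_a<(m+1)\Lambda$.

The point $(m+1)\Lambda$ cuts the image of the interval of $c$ into a left part of length $\lambda'_c$ and a right part of length $\lambda'_a$. Label their preimages by $c$ and $a$ respectively, and induce on $[0,\Lambda)$. A point whose image is to the left of $(m+1)\Lambda$ returns after $m$ further steps in the old interval of $a$. Every other point returns after $m+1$ such steps.

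The new top order is the old one. The new bottom order consists of $a$, the letters that followed $c$, the letters of $\cB$ that preceded $c$, and finally $c$. So the induced map is cylindrical, with lengths $\lambda'$ and with the required words, where $i=0$.

\subsubsection*{Case 2}
Suppose that $\pi_t(c)<d-1$. Let $\mathcal C=\{\beta:\pi_t(\beta)\leq\pi_t(c)\}$ and $s=\sum_{\beta\in\mathcal C}\lambda_\beta$. When $\lambda_a>s$, induce on $[s,\Lambda+\lambda_a)$. The interval $[\Lambda,\Lambda+s)$ splits into pieces with return words $a\beta$, $\beta\in\mathcal C$, and we label each piece by its letter $\beta$. All other points return in one step.

The induced map is cylindrical, with top order $\cB\setminus\mathcal C,\ \mathcal C,\ a$ and with the old bottom order. Its lengths are the old ones, except that $\lambda_a$ becomes $\lambda_a-s$. The inverse of this change of lengths is linear and preserves positivity. The induced map falls under Case 1, and composing the two inductions completes the proof.
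\end{proof}

All endpoints used above lie in orbits of singularities. The moves therefore define sections in the Cantor model, as required in Section \ref{sec:cyl}.

\section{Birkhoff Sums and Suspension Data}\label{app:susp}

\begin{proof}[Proof of Proposition \ref{prop:susp}]
List the floors of level $n$ from left to right as $F_1,\dots,F_m$. Let $\alpha(i)$ be the letter of the tower of $F_i$. If $F_i=T^jX_{n,\alpha}$, let $x_i=T^jy_\alpha$, where $y_\alpha$ is the point chosen in Section \ref{sec:not}. Put $\Sigma_i=\sum_{l<i}\tau^{(n)}_{\alpha(l)}$. Then
$$\sum_\alpha\tau^{(n)}_\alpha\omega_\alpha=\sum_{i=1}^m(\Sigma_{i+1}-\Sigma_i)\,\varphi(x_i).$$

We bound the partial sums $\Sigma_i$. Let $F_i=T^jX_{n,\alpha}$, and let $w_0,w_1,\dots$ be the $T$-itinerary of $X_{n,\alpha}$ up to its return. Computing the left endpoint of $F_i$ in two ways gives
$$\sum_{l<i}\lambda^{(n)}_{\alpha(l)}=\sum_{\pi^{(n)}_t(\beta)<\pi^{(n)}_t(\alpha)}\lambda^{(n)}_\beta+\sum_{0\leq s<j}(\Omega_\pi\lambda)_{w_s}.$$
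This holds for every positive $\lambda^{(n)}$, with $\lambda=B_n^{\mathsf T}\lambda^{(n)}$, because the combinatorics of the towers depends only on the path. It is therefore an identity of linear forms, and we may substitute $\tau^{(n)}$:
$$\Sigma_i=\sum_{\pi^{(n)}_t(\beta)<\pi^{(n)}_t(\alpha)}\tau^{(n)}_\beta-\sum_{0\leq s<j}h^{(0)}_{w_s}.$$
The first sum lies in $[0,h^{(n)}_\alpha]$ by \eqref{eq:susp}. The second lies in the same interval because $h^{(n)}=B_nh^{(0)}$. Hence $|\Sigma_i|\leq H_n$ for $i\leq m$.

Moreover, $\Sigma_1=0$ and $\Sigma_{m+1}=\sum_\alpha q_{n,\alpha}\tau^{(n)}_\alpha=\sum_\alpha\tau_\alpha$. Since $x_1<\dots<x_m$, summation by parts gives
$$\Big|\sum_\alpha\tau^{(n)}_\alpha\omega_\alpha\Big|\leq VH_n+\Big|\sum_\alpha\tau_\alpha\Big|\sup|\varphi| .$$
As $H_n\geq H_0>0$, the proposition follows.
\end{proof}

\end{document}
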